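\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\N}{{\mathcal N}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}
\title[Classification of star products]
{Classification of star products with separation of variables on K\"ahler-Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the star products with separation of variables on an arbitrary smooth K\"ahler-Poisson manifold are in bijection with the formal deformations of its K\"ahler-Poisson tensor. No condition is imposed on the rank or the singularities of the tensor, and no equivalence relation is involved. The bijection is given by an explicit formula, which corrects the K\"ahler potential by an analogue of Stirling's series. As applications, we determine which star products on a dense pseudo-K\"ahler subset extend smoothly, and which infinitesimal deformations of a formal symplectic groupoid with separation of variables come from pairs of star products.
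\end{abstract}

\maketitle

\section{Introduction}

By Kontsevich's theorem \cite{K}, the equivalence classes of star products \cite{BFFLS} on a Poisson manifold correspond to the equivalence classes of formal deformations of the Poisson structure. On a pseudo-K\"ahler manifold a sharper statement holds. Karabegov proved in \cite{CMP1} that the star products with separation of variables themselves are in bijection with the formal deformations of the pseudo-K\"ahler form.

A K\"ahler-Poisson manifold is a complex manifold with a possibly degenerate Poisson tensor $g^{lk}$ of type $(1,1)$. A star product on it has separation of variables if it differentiates its first argument only in antiholomorphic directions and its second argument only in holomorphic ones. In \cite{LMP} such a product was constructed modulo $\nu^4$, and it was suggested that Kontsevich's formality might have an analogue in this setting. Complete products were obtained for special degenerations in \cite{E}, \cite{LTW}, and \cite{Ext}. The existence question in general is stated as open in \cite{Ext}.

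Towards a classification, two orders are known. All star products with separation of variables on $(M,g^{lk})$ have the same formal symplectic groupoid \cite{CMP3}. Two of them determine an infinitesimal deformation of this groupoid over a tensor $g^{lk}+\e h^{lk}$ \cite{Inf}. This raises the question whether a star product is described to all orders by semiclassical data of the same kind.

We show that it is. A \emph{formal K\"ahler-Poisson tensor} on a complex manifold $M$ is a series $g_\nu=g_0+\nu g_1+\ldots$ of smooth complex-valued tensors of type $(1,1)$ which satisfies the Jacobi identity. Given a smooth volume form on $M$, we construct a local bijection $Q$ from the formal K\"ahler-Poisson tensors onto the star products with separation of variables (Theorem \ref{T:main}). The product $Q(g_\nu)$ quantizes $g_0$. Thus every star product with separation of variables has a classifying tensor, and every formal tensor occurs. This is the classification that a formality theorem would give, although we do not construct an $L_\infty$-morphism.

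The simplest example shows that the classifying tensor cannot be just the inverse of the classifying form of \cite{CMP1}. For $g=z+\bar z$ on $\C$, the standard product on the set $g\neq0$ gives
\[
 \bar z\ast z=z\bar z+\nu g+\frac{\nu^2}{2}-\frac{\nu^3}{12g}+\ldots .
\]
The poles disappear if the potential $\nu^{-1}(g\log g-g)$ is completed to Stirling's series for the logarithm of the Gamma function. In Section \ref{S:pot} we define this correction in general, and in Section \ref{S:reg} we prove that it removes all poles. The resulting formulas have denominators and apply only to exact solutions of the Jacobi identity. For this reason we cannot invert $Q$ by the usual induction on the order in $\nu$. The main part of the proof is Section \ref{S:disc}, where $Q$ is inverted over a nonarchimedean disc. The last two sections pass to normal domains and then to smooth functions.

Several ideas are borrowed. Resolving a Poisson structure by a symplectic Lie algebroid in order to quantize it goes back to \cite{NT}. The end of the proof of Lemma \ref{L:wall} is a formal version of the extension criterion of \cite{Ext}. Proposition \ref{P:spec} rests on the classical heat equation behind the half-form correction. Lemma \ref{L:collapse} imitates Langton's semistable reduction \cite{La}. The last section was suggested by Joris's theorem \cite{J} and by the description of seminormal functions through valuation rings \cite{HK}.

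\section{Products on polarized algebroids}

All rings of functions are commutative $\C$-algebras. A \emph{polarized algebroid} of rank $n$ over a ring $R$ is a Lie-Rinehart algebra $B=B'\oplus B''$, where $B'$ and $B''$ are free modules of rank $n$ closed under the bracket, together with a $\C$-linear mapping $\dv:B\to R$ such that
\[
 \dv(fv)=f\dv v+v(f),\qquad \dv[u,v]=u(\dv v)-v(\dv u).
\]
The model is the algebra of complex vector fields on a holomorphic chart with a volume form. The action of $B$ on $R$ need not be faithful. The elements of $R$ annihilated by $B$ are called \emph{constants}.

A \emph{frame} consists of bases $\{e_k\}$ of $B'$ and $\{\bar e_l\}$ of $B''$. We write $e_a$ for any of these $2n$ vectors and set $[e_a,e_b]=\varkappa_{ab}^ce_c$. Polydifferential operators are understood as elements of the tensor powers over $R$ of the enveloping algebra $U(B)$. The ordered monomials $\bar e^\alpha e^\beta$ form a basis of $U(B)$ (see \cite{R}). A \emph{K\"ahler-Poisson tensor} is an element $\pi=\pi^{lk}\bar e_l\otimes e_k$ whose bivector satisfies $[\pi,\pi]=0$. The image $\pi(B^\ast)$ of that bivector is closed under the bracket.

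\begin{lemma}\label{L:coord}
Any homomorphism $R\to R_0$ lifts to a homomorphism $R\to R_0[[x,y]]$, with $n$ variables $x^k$ and $n$ variables $y^l$, under which $B$ becomes the algebroid of formal vector fields. Here $B'$ is spanned by $\p_k=\p/\p x^k$, $B''$ is spanned by $\bar\p_l=\p/\p y^l$, and $\dv$ is the divergence for a volume form $\exp(\varphi)\,dx\,dy$.
\end{lemma}
\begin{proof}
The ring $\mathrm{Hom}_R(U(B),R_0)$, with the product dual to the Leibniz rule, is a ring of formal series in $2n$ variables over $R_0$. A function $f$ defines its element $D\mapsto Df$. A vector $v\in B$ defines the derivation $(v\phi)(D)=\phi(Dv)$. Brackets are preserved, and a frame gives a basis of the formal vector fields. The formal Frobenius theorem provides $x,y$, and the formal Poincar\'e lemma provides $\varphi$.
\end{proof}

Now let $R$ be complete in a submultiplicative ultrametric norm which is trivial on $\C$. A frame is \emph{integral} if the operators $e_a$ and the functions $\varkappa_{ab}^c$ and $\dv e_a$ have norm at most one. A \emph{product} in an integral frame is an associative series
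\begin{equation}\label{E:prod}
 f\ast g=fg+\sum_{\alpha,\beta\neq0}c_{\alpha\beta}\,(\bar e^\alpha f)(e^\beta g)
\end{equation}
with $c_{\alpha\beta}\to0$ and $\sup\|c_{\alpha\beta}\|<1$. We denote by $G$ the matrix of the coefficients with $|\alpha|=|\beta|=1$. On a holomorphic chart, a star product with separation of variables is a product for the $\nu$-adic norm.

\begin{lemma}\label{L:prod}
Let $\ast$ and $\hat\ast$ be products with $\|G\|,\|\hat G\|\le\theta<1$.

{\rm(a)} $\|c_{\alpha\beta}\|\le\theta^{(|\alpha|+|\beta|)/2}$ and $\|[G,G]\|\le\theta^{5/2}$.

{\rm(b)} $\|c_{\alpha\beta}-\hat c_{\alpha\beta}\|\le\theta\|G-\hat G\|$ if $|\alpha|+|\beta|>2$.

{\rm(c)} Suppose that, after an extension of the ring which does not increase norms, the frame is expressed through a new integral frame by a matrix of norm at most $N\ge1$, where $N^3\theta^{1/2}<1$. Then $\ast$ is a product in the new frame, and $G$ transforms as a tensor up to an error of norm at most $N^3\theta^{3/2}$.
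\end{lemma}
\begin{proof}
Call $d=|\alpha|+|\beta|$ the degree of $c_{\alpha\beta}$. Let $\alpha=\gamma+\gamma'$ with $\gamma,\gamma'\neq0$. We compare the coefficients at $(\bar e^\gamma f)(\bar e^{\gamma'}g)(e^\beta k)$ in the associativity identity, using the basis $\bar e^\alpha e^\beta$. In $(f\ast g)\ast k$ this coefficient is a positive integer multiple of $c_{\alpha\beta}$, because in the quadratic terms $g$ always carries a factor from $B'$. In $f\ast(g\ast k)$ it is a sum of terms $c_{\gamma\beta_1}Dc_{\alpha_2\beta_2}$ with $\|D\|\le1$, $|\alpha_2|\ge|\gamma'|$, and $|\beta_1|+|\beta_2|\ge|\beta|$. The case $|\beta|\ge2$ is symmetric. Thus a coefficient of degree $d>2$ is a fixed bilinear expression in pairs of coefficients of total degree at least $d$.

Set $\theta_1=\sup\|c_{\alpha\beta}\|$. Induction on $j$ gives $\|c_{\alpha\beta}\|\le\max(\theta^{d/2},\theta_1^j)$ for all $j$. This proves the first bound in (a). The second follows from the Jacobi identity for the commutator of $\ast$. The bilinear expressions also show that the differences of degree $d>2$ are at most $\theta$ times the supremum of all differences, whence (b). Finally, a monomial of degree $d$ has coefficients of norm at most $N^d$ in the new frame, so (c) follows from (a).
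\end{proof}

\section{A corrected K\"ahler potential}\label{S:pot}

We first recall the nondegenerate case in coordinates $x,y$ (on a manifold, $x=z$ and $y=\bar z$). Let $\Phi_\hbar=\hbar^{-1}\Phi+\Phi_0+\hbar\Phi_1+\ldots$, where $\hbar$ is an auxiliary formal parameter and $\p_k\bar\p_l\Phi$ is inverse to $\pi^{lk}$. By \cite{CMP1}, there is a star product with separation of variables whose left multiplication operator $L_f$ is the unique formal differential operator that satisfies $L_f1=f$ and commutes with
\begin{equation}\label{E:right}
 y^l\quad\mbox{and}\quad\bar\p_l+\bar\p_l\Phi_\hbar .
\end{equation}
By Gammelgaard's formula \cite{G}, its coefficient at $\hbar^r$ is a universal linear combination of contractions of the derivatives of the arguments and the mixed derivatives of the potentials by at most $3r$ copies of $\pi$. Evaluating in normal coordinates, one rewrites it through the covariant derivatives of the arguments, the curvature, and the forms $\p\bar\p\Phi_j$ (compare \cite{BW}). These statements are polynomial identities in the derivatives of the potentials, so they hold over any ring.

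Let $\pi$ be a nondegenerate K\"ahler-Poisson tensor on a polarized algebroid. Its inverse $\omega$ is a closed $(1,1)$-form. The K\"ahler connection is defined as usual by the mixed brackets and the condition $\nabla\omega=0$. Subtracting from $\dv$ the divergence for the volume form $\omega^n$, we get a closed 1-form $\vartheta$,
\begin{equation}\label{E:theta}
 \vartheta(e_a)=e_a(\log\det\pi)+\dv e_a+\varkappa_{ab}^b .
\end{equation}
We write it symbolically as $\vartheta=d\log H$. In coordinates, $H=\exp(\varphi)\det\pi$. Consider the modular vector
\[
 \xi=\pi^{lk}\bigl(\vartheta(e_k)\bar e_l-\vartheta(\bar e_l)e_k\bigr).
\]
Since $B'$ and $B''$ are complementary Lie subalgebras, there is a unique factorization
\[
 \exp(s\xi)=\exp(a')\exp(a''),\qquad a'\in sB'[[s]],\quad a''\in sB''[[s]].
\]
Define functions $\tau_j$ and numbers $b_j$ by
\[
 \sum_{j\ge1}\frac{\tau_js^j}{j!}=\bigl(\exp(-a')-1\bigr)\log H,\qquad
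 \frac1{2\sinh(s/2)}=\frac1s+\sum_{j\ge1}b_js^j .
\]
The functions $\tau_j$ involve $\log H$ only through $\vartheta$, and $\tau_j$ is homogeneous of degree $j$ in $\pi$. For example, $\tau_1=\pi^{lk}\vartheta(\bar e_l)\vartheta(e_k)$ and $b_1=-1/24$. We set
\begin{equation}\label{E:pot}
 \Phi_\hbar=\frac1\hbar\Phi+\frac12\varphi+\sum_{j\ge1}b_j\hbar^j\tau_j .
\end{equation}
The form $\p\bar\p\varphi=\p\bar\p\log H-\p\bar\p\log\det\pi$ is expressed through $\vartheta$ and the Ricci form. So the covariant formula for the star product with potential (\ref{E:pot}) makes sense on the algebroid. We denote its coefficient at $\hbar^r$ by $C_r(\pi)$.

\begin{lemma}\label{L:univ}
The series $\sum\hbar^rC_r(\pi)$ is associative and does not depend on the frame. We have $C_1(\pi)=\pi$, and $C_r(\lambda\pi)=\lambda^rC_r(\pi)$ for an invertible constant $\lambda$. In a frame, the coefficients of $C_r(\pi)$ are universal polynomials in the entries of $\pi$ and $\pi^{-1}$, the functions $\varkappa_{ab}^c$ and $\dv e_a$, and their derivatives along the frame. There is $K\ge2$, depending only on an upper bound for $n$, such that $Kr$ bounds the total order of $C_r(\pi)$ and the total number of factors and derivatives in each monomial.
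\end{lemma}
\begin{proof}
The first two sentences are checked in coordinates, using Lemma \ref{L:coord} with $R_0=R$. The Christoffel symbols in a frame and the components of $\xi$ are polynomials of the stated kind. The coefficient of $a'$ at $s^j$ is obtained from $j$ copies of $\xi$ by brackets and projections to $B'$ and $B''$. Hence the monomials in $\tau_j$ have size $O(j)$. The bound now follows from the bound $3r$ on the number of contractions.
\end{proof}

We fix these polynomials and denote by $P_r(\pi)$ those which give the part of order $(1,1)$. They make sense for any invertible matrix $\pi$.

Finally, let $R$ be a domain and $\pi$ an arbitrary K\"ahler-Poisson tensor. Over the field of fractions, its image $\F=\F'\oplus\F''$, with the restriction of $\dv$, is a polarized algebroid on which $\pi$ is nondegenerate. We define $C_r(\pi)$ using $\F$. This is an operator on $B$ with coefficients in the field of fractions. It commutes with injective homomorphisms of domains compatible with the frames.

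\section{Regularity of the corrected star product}\label{S:reg}

Let $V$ be a valuation ring. A tilde will denote reduction modulo the maximal ideal. A derivation $v$ is \emph{logarithmic} if $v(f)\in fV$ for all $f\in V$. If $\det\pi\neq0$, there is a frame in which
\begin{equation}\label{E:smith}
 \pi=\sum_i\sigma_i\,\bar e_i\otimes e_i ,
\end{equation}
and each $\sigma_i$ equals $1$ or is a nonunit. We write $\sigma_a=\sigma_i$ for both $e_a=e_i$ and $e_a=\bar e_i$. After totally ramified quadratic extensions, which preserve logarithmic derivations, we choose $\rho_a$ with $|\rho_a|^2=|\sigma_a|$, taking $\rho_a=1$ if $\sigma_a=1$.

\begin{lemma}\label{L:mean}
If the vectors $\rho_ae_a$ are logarithmic, they span a polarized algebroid $\Lambda$ on which $\pi$ is nondegenerate.
\end{lemma}
\begin{proof}
The vectors $\sigma_ae_a$ are logarithmic and span $\pi(B^\ast)$, which is closed under the bracket. Hence $|\sigma_a\sigma_b\varkappa_{ab}^c|\le|\sigma_c|$. Together with $|\varkappa_{ab}^c|\le1$ this gives $|\rho_a\rho_b\varkappa_{ab}^c|\le|\rho_c|$. The remaining terms in the brackets and divergences have the coefficients $\rho_ae_a(\rho_b)/\rho_b$, which are integral.
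\end{proof}

\begin{proposition}\label{P:spec}
Let $B$ act on $V$ by logarithmic derivations, and let $\pi$ be any K\"ahler-Poisson tensor over $V$. Then $C_r(\pi)$ has coefficients in $V$, and its reduction is $C_r(\tilde\pi)$.
\end{proposition}
\begin{proof}
Replacing $B$ by its direct summand $B\cap\F$, we assume that $\det\pi\neq0$. By Lemmas \ref{L:univ} and \ref{L:mean}, $C_r(\pi)$ is integral on $\Lambda$, and its reduction comes from the operator $C_r$ of $\tilde\Lambda$.

Write $\tilde\Lambda=\I\oplus\N$, where $\I$ is spanned by the vectors with $\sigma_a=1$ and $\N$ by the others. The mapping $\tilde\Lambda\to\tilde B$ annihilates $\N$ and identifies $\I$ with the image of $\tilde\pi$. The equation $d\omega=0$ gives
\[
 |\varkappa_{ab}^c|\le|\sigma_c|/\min(|\sigma_a|,|\sigma_b|).
\]
So $|\rho_a\rho_b\varkappa_{ab}^c/\rho_c|^2$ is bounded by $|\varkappa_{ab}^c|\max(|\sigma_a|,|\sigma_b|)$, as well as by $|\sigma_a\sigma_b/\sigma_c|$. It follows that $\I$ is a subalgebroid and $\N$ is an abelian ideal. Moreover, $\N$ acts by zero and has zero divergence.

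Apply Lemma \ref{L:coord} to $\I$. Then $\N$ becomes a flat symplectic bundle. Its Lagrangian subbundles $\N''$ and $\N'$ are parallel along $\I''$ and $\I'$, respectively. In suitable flat Darboux coordinates $(u,v)$ they are given by $u=Z(x)v$ and $u=\bar Z(y)v$, where $Z,\bar Z$ are symmetric and $Y=Z-\bar Z$ is invertible. Thus $\tilde\Lambda$ becomes the algebroid of vector fields in $x,y,u,v$. Its holomorphic coordinates are $x$ and $w=u-Zv$, and its antiholomorphic coordinates are $y$ and $\bar w=u-\bar Zv$.

The symplectic form and the volume form are the products of those of $\I$ with constant forms in $u,v$. So $H$ and $\tau_j$ are those of $\I$, while $\varphi$ decreases by $\log\det Y$. The potential $\Phi$ increases by the potential $\Psi=\frac12(w-\bar w)^TY^{-1}(w-\bar w)$ of the constant symplectic form. Hence $\exp\Phi_\hbar$ is that of $\I$ multiplied by
\[
 (\det Y)^{-1/2}\exp(\Psi/\hbar).
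\]
This Gaussian is annihilated by the heat operators
\[
 {\mathcal H}_l=\bar\p_l-\frac\hbar2\,(\bar\p_l\bar Z^{ij})\frac{\p^2}{\p\bar w^i\p\bar w^j}.
\]
The operator $\exp(-\Phi_\hbar){\mathcal H}_l\exp(\Phi_\hbar)$ is built from the operators (\ref{E:right}) of $\tilde\Lambda$, so it commutes with all $L_f$. On functions of $x,y$ it acts as the second operator (\ref{E:right}) of $\I$. These functions form a subalgebra, on which $\N$ acts by zero. By the characterization of $L_f$, the induced product is the product of $\I$.
\end{proof}

Next let $S$ be a discrete valuation ring with uniformizer $\zeta$, and let $\det\pi$ have finite order $m\ge1$. We say that $\pi$ is a \emph{wall} if $m=1$ and both $B'$ and $B''$ contain vectors which are not logarithmic.

\begin{lemma}\label{L:dich}
If $\pi$ is not a wall, there are a frame of $B$ and weights $w_a\in\frac12{\mathbb Z}_{\ge0}$ with $\sum w_a=m$ such that the vectors $\zeta^{w_a}e_a$ are logarithmic and span a polarized algebroid over $S[\zeta^{1/2}]$ on which $\pi$ is nondegenerate.
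\end{lemma}
\begin{proof}
Take the frame (\ref{E:smith}) with $\sigma_a=\zeta^{m_a}$. Let $\eta$ be the covector of the dual frame with $\pi(\eta)=\pm\sigma_ae_a$. The Lie derivative of $\omega$ along $\pi(\eta)$ is $\pm d\eta$. Therefore
\begin{equation}\label{E:mod}
 \vartheta(\sigma_ae_a)=\dv(\sigma_ae_a)\pm\sum_i\sigma_i\,\eta([\bar e_i,e_i]).
\end{equation}
By (\ref{E:theta}), the form $\vartheta-m\,d\zeta/\zeta$ is regular. If $m_a=0$, then (\ref{E:mod}) shows that $e_a$ is logarithmic. If $m_a=1$, the sum in (\ref{E:mod}) is divisible by $\zeta$. Indeed, for $\sigma_i=1$ the bracket $[\bar e_i,e_i]$ lies in $\pi(B^\ast)$, on which $\eta$ is divisible by $\zeta$. Thus
\[
 (m-1)\,e_a(\zeta)\equiv0\pmod\zeta .
\]
For $m\ge2$ it follows that all the vectors $\zeta^{m_a/2}e_a$ are logarithmic, and Lemma \ref{L:mean} applies.

Let $m=1$ and $\sigma_1=\zeta$, and suppose, say, that $B''$ is logarithmic. If $e_1$ is logarithmic, Lemma \ref{L:mean} applies again. Otherwise give $e_1$ weight one and the other vectors weight zero. The resulting module consists of all logarithmic vectors, so it is closed under the bracket.
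\end{proof}

The next lemma treats walls. We will need it over rings with nilpotents.

\begin{lemma}\label{L:wall}
Let $S$ be a local ring and $\pi$ a K\"ahler-Poisson tensor over $S$ such that $\delta=\det\pi$ is a nonunit and is not a zero divisor. Suppose that both $B'(\delta)$ and $B''(\delta)$ contain units. Then the coefficients of $C_r(\pi)$, a priori in $S[1/\delta]$, lie in $S$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{L:coord} to $S\to S/\delta$. The image of $\delta$ can be taken as a coordinate. By induction on $j$, an element of $S$ whose image is divisible by $\delta^j$ is itself divisible by $\delta^j$. So we may work in $\hat S=(S/\delta)[[x,y]]$.

The form $\omega$ is closed and $\delta\omega$ is regular. Expanding in $\delta$, we find that $\omega=\delta^{-1}d\delta\wedge du$ plus a regular form, for some series $u$ without constant term. Since $\omega$ has type $(1,1)$, we have
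\[
 \p\delta\wedge\p u\equiv0,\qquad\bar\p\delta\wedge\bar\p u\equiv0\pmod\delta .
\]
Thus $u$ is constant on the fibers of both projections of the hypersurface $\delta=0$. In other words, $u\equiv f(x)\equiv-\bar f(y)$ modulo $\delta$.

The adjugate of $\pi$ has a unit entry, because $d\delta$ has one. Hence $df$ has a unit entry, and $f+\bar f$ is a unit multiple of $\delta$. Take $f$ and $\bar f$ as the coordinates $x^1$ and $y^1$, changing both signs if necessary, and set $t=x^1+y^1$. Then
\[
 \Phi=t\log t-t+\phi ,
\]
where $\phi\in\hat S$ has no linear terms. The matrix $(\p_k\bar\p_l\phi)_{k,l\ge2}$ is invertible, since $t\det\omega$ is a unit.

The entries $\pi^{1k}$ and $\pi^{l1}$ are divisible by $t$, and $\pi^{11}\equiv t$ modulo $t^2$. Also, $\log H-\log t$ is regular up to a constant. So $\xi$ is regular, and $\xi(x^1)\equiv-1$, $\xi(t)\equiv0$ modulo $t$. As $\exp(a'')$ fixes $x$, we get
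\[
 \exp(a')x^1=\exp(s\xi)x^1\equiv x^1-s\pmod t .
\]
As $\exp(a')$ fixes $y$, the series $\exp(a')(t+s)$ is a unit multiple of $t$. Therefore $\exp(-a')t$ is a unit multiple of $t+s$, and $\tau_j-\p_t^j\log t$ is regular. We conclude that $\Phi_\hbar=\Sigma(t)+\phi_\hbar$, where $\phi_\hbar\in\hbar^{-1}\phi+\hat S[[\hbar]]$ and
\[
 \Sigma(t)=\frac{t\log t-t}\hbar+\sum_{j\ge1}b_j\hbar^j\p_t^j\log t .
\]
By the definition of $b_j$, we have $\Sigma(t+\hbar)-\Sigma(t)=\log(t+\hbar/2)$.

It follows that the operators
\begin{align*}
 A_1&=\exp(-\Phi_\hbar)\exp(\hbar\p_1)\exp(\Phi_\hbar)\\
 &=(t+\hbar/2)\exp\bigl(\phi_\hbar(x^1+\hbar)-\phi_\hbar(x^1)\bigr)\exp(\hbar\p_1)
\end{align*}
and $A_k=\hbar\p_k+\hbar\p_k\phi_\hbar$, $k\ge2$, are regular. They commute with (\ref{E:right}), so they are left multiplication operators, as are the $x^k$. Their values at $\hbar=0$ are $t\exp(\p_1\phi)$ and $\p_k\phi$, which together with $x$ form a coordinate system.

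The set of $f\in\hat S[[\hbar]]$ with regular $L_f$ is a subalgebra for the star product. It contains $x^k$ and $A_k1$, so it is dense in the $(x,y,\hbar)$-adic topology. It is also closed, because the ideals $(t^j)$ are closed. Hence all the operators $L_f$ are regular.
\end{proof}

\begin{theorem}\label{T:reg}
If $\pi$ is a K\"ahler-Poisson tensor over a noetherian normal domain $R$, then the operators $C_r(\pi)$ have coefficients in $R$.
\end{theorem}
\begin{proof}
It suffices to treat the localization at a prime of height one. There we replace $B$ by $B\cap\F$. If $\det\pi$ is a unit, we use Lemma \ref{L:univ}. If $\pi$ is a wall, we use Lemma \ref{L:wall}. Otherwise $C_r(\pi)$ is integral in the frame $\zeta^{w_a}e_a$ of Lemma \ref{L:dich}. These vectors preserve $R[\zeta^{1/2}]$, so their monomials are integral combinations of the monomials in $e_a$.
\end{proof}

\section{Products over a nonarchimedean disc}\label{S:disc}

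By a \emph{ground field} we mean an algebraically closed field $\K\supset\C$ which is complete in a nontrivial nonarchimedean absolute value, trivial on $\C$. Let $\K^\circ$ be its valuation ring and $\tilde\K$ its residue field. Denote by $R$ the ring of series in $\zeta$ with bounded coefficients in $\K$, and by $T\subset R$ the Tate algebra of series whose coefficients tend to zero. They are the rings of bounded analytic functions on the open and the closed unit disc, with the supremum norm. The reductions of their unit balls are $\tilde\K[[\zeta]]$ and $\tilde\K[\zeta]$. We refer to \cite{BGR} for the standard facts about these rings.

The action of $B$ is not assumed to be $\K$-linear. A vector of an integral frame acts as $e_a(\zeta)\p_\zeta+\sum\zeta^jd_{aj}$, where $d_{aj}$ are derivations of $\K$ of norm at most one, applied to the coefficients. On the bounded functions on a subdisc of radius $s$ it has norm at most $1/s$. The same bound holds on the complement of finitely many open discs of radius $s$. We fix a constant $\lambda\in\K$ with $0<|\lambda|<1$. Its rational powers are also constants.

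For a K\"ahler-Poisson tensor over $T$ or $R$ we have, in any integral frame,
\begin{equation}\label{E:bound}
 \|C_r(\pi)\|\le\|\pi\|^r .
\end{equation}
For $T$ this follows from Theorem \ref{T:reg} and from Proposition \ref{P:spec} for the Gauss valuation, after dividing $\pi$ by a rational power of $\lambda$. For $R$, apply this to the closed disc of radius $|\rho|$ and the frame $\rho e_a$, where $\rho$ is a constant, and let $|\rho|\to1$. Thus, if $\|\pi\|<1$, the series $\sum C_r(\pi)$ is a product. It satisfies $\|G-\pi\|\le\|\pi\|^2$, so that $\|G\|=\|\pi\|$.

\begin{theorem}\label{T:disc}
Every product over $R$ with $\|G\|\le|\lambda|$ equals $\sum C_r(\pi)$ for a unique K\"ahler-Poisson tensor $\pi$ over $R$ with $\|\pi\|<1$.
\end{theorem}

The rest of this section is devoted to the proof. Throughout we write $p=G/\lambda$. By Lemma \ref{L:prod}, $\|[p,p]\|\le|\lambda|^{1/2}$, so the reduction $\tilde p$ is a K\"ahler-Poisson tensor. We begin with the case where $p$ is invertible.

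\begin{lemma}\label{L:fix}
Consider a frame and a matrix $p$ over a Banach $\K$-algebra $E$. Suppose that $e_a$, $\varkappa_{ab}^c$, $\dv e_a$, $p$, and $p^{-1}$ have norm at most $N\ge1$, where $N^{20K}|\lambda|\le1$. Then the equation
\begin{equation}\label{E:fix}
 \pi+\sum_{r\ge2}\lambda^{r-1}P_r(\pi)=p
\end{equation}
has exactly one solution with $\|\pi-p\|<1/N$, and this solution satisfies $\|\pi-p\|\le|\lambda|^{9/10}$. If $N=1$ and $p$ comes from a product $\ast$, then $\pi$ is a K\"ahler-Poisson tensor and $\ast=\sum\lambda^rC_r(\pi)$.
\end{lemma}
\begin{proof}
On the given ball, $\pi$ and $\pi^{-1}$ have norm at most $N$. By Lemma \ref{L:univ}, the sum in (\ref{E:fix}) has norm at most $|\lambda|^{9/10}$ and Lipschitz constant at most $N^2|\lambda|^{9/10}<1$. This proves the first assertion.

For the second, apply Lemma \ref{L:coord} to the identity mapping of the unit ball of $E$. We get an isometric embedding of $E$ into the ring of series in $x,y$ with bounded coefficients in $E$, and it fixes $\lambda$. By uniqueness, it suffices to find a K\"ahler-Poisson solution in that ring. There the homotopy operators of the Poincar\'e lemma have norm at most one. So any $(1,1)$-form $\chi$ is within $\|d\chi\|$ of a closed $(1,1)$-form. Applying this to $p^{-1}$, we find a K\"ahler-Poisson tensor $\pi_1$ within $|\lambda|^{1/2}$ of $p$.

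Let $\ast_1=\sum\lambda^rC_r(\pi_1)$ have the matrix $G_1$, and set $\theta=(G-G_1)/\lambda$. Then $\|\theta\|\le|\lambda|^{1/2}$. By Lemma \ref{L:prod}(b), the two products differ by $\lambda\theta$ up to terms of norm at most $|\lambda|^2\|\theta\|$. Subtracting the Jacobi identities for their commutators, we get
\[
 \|[\pi_1,\theta]\|\le|\lambda|^{1/2}\|\theta\| .
\]
Hence $\pi_1^{-1}-\pi_1^{-1}\theta\pi_1^{-1}$ is within $|\lambda|^{1/2}\|\theta\|$ of a closed form $\pi_2^{-1}$. Replacing $\pi_1$ by $\pi_2$ multiplies $\|\theta\|$ by at most $|\lambda|^{1/2}$. The iteration converges to a K\"ahler-Poisson tensor whose product has the matrix $G$. By Lemma \ref{L:prod}(b), that product is $\ast$.
\end{proof}

The next lemma finds the symplectic foliation of a product.

\begin{lemma}\label{L:collapse}
Let $\ast$ be a product over $T$ with $\|G\|\le|\lambda|$. There is a polarized subalgebroid $\F\subset B$ with an integral frame, formed by integral combinations of the given frame, such that $\ast$ is a product on $\F$ with $\|p\|\le1$ and $\det\tilde p\neq0$. If $\ast=\sum C_r(\pi)$ with $\|\pi\|<1$, then $\pi$ is a tensor on $\F$, and $\|\pi-G\|\le|\lambda|^2$ in the frame of $\F$.
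\end{lemma}
\begin{proof}
Let $r$ be the rank of $\tilde p$ over $\tilde\K[\zeta]$, and $d$ the degree of the greatest common divisor of its minors of order $r$. If $r=n$, take $\F=B$. Otherwise we perform the following step, in which $p$ is transformed as a tensor.

By the Smith normal form, after an integral change of frame,
\[
 p=\begin{pmatrix}p_0&p_1\\p_2&p_3\end{pmatrix},\qquad\det\tilde p_0\neq0,\quad\tilde p_1=0,\quad\tilde p_2=0,\quad\tilde p_3=0,
\]
with $p_0$ of size $r$. Call the first $r$ vectors of each basis tangent and the others normal. A \emph{tilt} adds to the tangent vectors integral combinations of the normal ones. It replaces $p_1$ and $p_2$ by $p_1-p_0X$ and $p_2-X'p_0$. Submodules of $T^r$ are strictly closed (\cite{BGR}, Section 5.2.7), so we can choose $X,X'$ minimizing the norms of these blocks. They satisfy $\|X\|,\|X'\|<1$, because the norm is multiplicative and $\|\det p_0\|=1$. After this tilt, multiply the normal vectors by a scalar of absolute value
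\[
 \eta=\max\bigl(\|p_1\|,\ \|p_2\|,\ \|p_3\|^{1/2},\ |\lambda|^{1/8}\bigr).
\]

The tensor $p$ remains integral, and so does the frame. To see the latter, reduce modulo the elements of norm at most $\eta$ before rescaling. Then $p$ is a Poisson tensor concentrated in the block $p_0$. Its image is closed under the bracket and contains the tangent vectors multiplied by $\det p_0$. So the normal components of the brackets of tangent vectors have norm at most $\eta$, as required. By Lemma \ref{L:prod}(c), $\ast$ is a product in the new frame with $\|G\|\le|\lambda|$, and $G/\lambda$ has the same reduction as the transformed tensor $p$.

The new reduction still has the block $\tilde p_0$. So the pair $(r,-d)$ does not decrease lexicographically. It increases if $\eta>|\lambda|^{1/8}$. Indeed, if $\eta=\|p_1\|$, then by minimality the new block $\tilde p_1$ is not of the form $\tilde p_0X$, and some minor of order $r$ is not divisible by $\det\tilde p_0$. The case $\eta=\|p_2\|$ is the same. In the remaining case the rank increases.

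Thus either we reach $r=n$, or $(r,d)$ is eventually constant. From then on the off-diagonal blocks of each new reduction are divisible by $\tilde p_0$. So each step can be taken to be a tilt followed by the multiplication of the normal vectors by $\lambda^{1/8}$. The tangent vectors converge. Let $\F$ be the span of their limits. For every $j$, these limits and the normal vectors multiplied by $\lambda^{j/8}$ form an integral frame, in which $\ast$ has integral coefficients. Hence $\F$ is closed under the bracket, and all coefficients of $\ast$ involving a normal vector vanish.

Finally, suppose that $\ast=\sum C_r(\pi)$ and $\|\pi\|<1$ in one of these frames. By (\ref{E:bound}), $\|\pi\|\le|\lambda|$ and $\|\pi-G\|\le|\lambda|^2$. Then $\|\pi\|\le|\lambda|^{3/4}<1$ in the next frame. So these bounds hold in all the frames, which proves the last assertion.
\end{proof}

We call a product over $R$ in an integral frame a \emph{chart of index} $m$ if $\|p\|\le1$ and $\det\tilde p\in\tilde\K[[\zeta]]$ has finite order $m$. Fix the rank $n$, the number $|\lambda|$, and $m\ge1$. We consider all charts of index at most $m$ over all ground fields, and set
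\[
 \epsilon=|\lambda|^{1/(40Km)},\qquad N=\epsilon^{-2m}.
\]
By Weierstrass preparation, $\delta=\det p$ is a unit of norm one times a monic polynomial of degree at most $m$ with roots $a_i$ in the open disc. On the domain
\[
 U=\{|\zeta|<1,\ |\zeta-a_i|\ge\epsilon^2\mbox{ for all }i\}
\]
the bounds of Lemma \ref{L:fix} hold. We obtain a bounded analytic tensor $\pi$ on $U$, which we call the \emph{solution} of the chart.

Let $\E$ be the Banach algebra of series $\sum_{j\in{\mathbb Z}}f_j\zeta^j$ with bounded coefficients such that $f_j\to0$ as $j\to-\infty$. Laurent expansion near $|\zeta|=1$ embeds the bounded analytic functions on $U$ into $\E$. In $\E$, Lemma \ref{L:fix} applies with $N=1$. Therefore $\pi$ is a K\"ahler-Poisson tensor and $\ast=\sum\lambda^rC_r(\pi)$ on $U$. We have to show that $\pi$ extends over the holes. To this end we repeat the construction inside the holes, without changing $\lambda$.

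Let $a$ be a root of $\delta$ and $\epsilon\le s\le1$. A \emph{subchart} with center $a$ and radius $s$ consists of the following data:
\begin{itemize}
\item an extension of the ground field, together with extensions of the derivations $d_{aj}$ which have norm at most one and satisfy the relations of the algebroid;
\item a scalar $\rho$ with $|\rho|=s$, which defines the ring $R'$ of bounded series in $\zeta'=(\zeta-a)/\rho$;
\item an integral frame $e'=\gamma e$ over $R'$ such that $\|\gamma\|\le1$, $\|\det\gamma\|=\|\delta\|_{R'}$, and the tensor $p$ is integral in this frame.
\end{itemize}
Since $\|\delta\|_{R'}\ge\epsilon^m$, we have $\|\gamma^{-1}\|\le N$. By Lemma \ref{L:prod}(c), $\ast$ is again a chart in the frame $e'$, and its reduction is that of the transformed tensor $p$. Its index is the number of roots of $\delta$ in the subdisc. So the index lies between $1$ and $m$.

\begin{lemma}\label{L:zoom}
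Every root $a$ is the center of a subchart which either has radius $\epsilon$ or has a wall as its reduction.
\end{lemma}
\begin{proof}
We translate the coordinate so that $a=0$. The set of radii of subcharts contains $1$. We claim that it is closed. Given subcharts over fields $\K_i$ with radii $s_i\to s$, choose a nonprincipal ultrafilter. The bounded sequences in $\prod\K_i$, modulo those which tend to zero along it, form a ground field on which the derivations act termwise. The matrices $\gamma_i$ and $\gamma_i^{-1}$ are uniformly bounded, so they have coefficientwise limits. The integrality conditions bound finite expressions in these coefficients and their derivatives, and thus pass to the limit. The norm of the unit $\det\gamma_i$ is the absolute value of its constant term, so the condition on it also passes to the limit.

Take a subchart of minimal radius $s$. Suppose that $s>\epsilon$ and the reduction, of index $m'$, is not a wall. Lift the frame of Lemma \ref{L:dich} to an integral frame $e'_a$. The conclusion of that lemma says that the reductions of
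\[
 e'_a(\zeta'),\qquad\varkappa_{ab}^c,\qquad p^{ab}
\]
vanish to order at least $1-w_a$, $w_c-w_a-w_b$, and $w_a+w_b$, respectively. If the reduction of an integral series $f$ has order at least $j$, then $\|f(\rho'\zeta')\|\le|\rho'|^j$ for all $|\rho'|<1$ sufficiently close to one. Hence, for such $\rho'$, the frame $(\rho')^{w_a}e'_a$ and the tensor $p$ are integral on the disc $|\zeta'|<|\rho'|$. Both $\|\det\gamma\|$ and the norm of $\delta$ are multiplied by $|\rho'|^{m'}$. We obtain a subchart of smaller radius, which is a contradiction.
\end{proof}

\begin{proposition}\label{P:chart}
The solution of every chart has entries in $R$.
\end{proposition}
\begin{proof}
First let the reduction be a wall. Write $\pi=\pi_++\pi_-$ in $\E$, where $\pi_-$ contains the negative powers of $\zeta$. Suppose that $\eta=\|\pi_-\|>0$. Note that $\eta<1$. Let $J$ be the ideal of elements of $\K^\circ$ of absolute value at most $\eta$, and set $S=(\K^\circ/J)[[\zeta]]$. The unit ball of $\E$ modulo the elements of norm at most $\eta$ is $S[1/\zeta]$. The image of $\pi$ is a K\"ahler-Poisson tensor over $S$. Its determinant is a unit times $\zeta-\zeta_0$ with $\zeta_0$ nilpotent, and it satisfies the hypotheses of Lemma \ref{L:wall}. So $\|P_r(\pi)_-\|\le\eta$ for all $r$. Since $p_-=0$, equation (\ref{E:fix}) gives $\eta\le|\lambda|\eta$, which is impossible. Thus $\pi_-=0$.

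Now let $\Theta\le1$ be the supremum of $\|\pi_-\|$ over all charts of index at most $m$. Given a chart, choose for each root a subchart as in Lemma \ref{L:zoom}. The maximal discs among them are disjoint and contain the holes of $U$.

On a thin annulus along the inner side of the boundary of each of these discs, both the solution of the chart and that of the subchart are defined. We claim that they coincide. The operators $C_r(\pi)$ do not depend on the frame. The series $\sum\lambda^rC_r(\pi)$ can be reexpanded in the frame $e'$, since its terms are then bounded by $(|\lambda|N^{2K})^r$. So $\pi$ satisfies equation (\ref{E:fix}) of the subchart. Its distance from the matrix $p$ of the subchart is at most
\[
 \max\bigl(N^2|\lambda|^{9/10},\ N^3|\lambda|^{1/2}\bigr)<1/N .
\]
The claim now follows from the uniqueness in Lemma \ref{L:fix}.

A coefficient of $\pi_-$ is the residue of a form $\zeta^j\pi^{lk}d\zeta$, $j\ge0$, along the outer boundary. By the residue theorem, it is the sum of the residues along these annuli. On each annulus, $\zeta^j\pi^{lk}$ is a combination of the entries of the solution of the subchart with integral coefficients from $R'$, and $d\zeta=\rho\,d\zeta'$. A wall contributes zero by the first part of the proof. Any other subchart has $|\rho|=\epsilon$ and contributes at most $\epsilon\Theta$. Therefore $\Theta\le\epsilon\Theta$, and $\Theta=0$.
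\end{proof}

\begin{proof}[Proof of Theorem \ref{T:disc}]
Let $\rho$ be a small positive rational power of $\lambda$. On the closed disc of radius $|\rho|$, use the frame $\rho e_a$ and the constant $\lambda\rho^{-2}$. Lemma \ref{L:collapse} produces a chart on the corresponding open disc. By Proposition \ref{P:chart}, there is a K\"ahler-Poisson tensor $\pi$ on that open disc with $\ast=\sum C_r(\pi)$ and $\|\pi\|\le|\lambda|$ in the original frame.

On a closed disc there is at most one tensor with $\ast=\sum C_r(\pi)$ of norm less than one in an integral frame. This follows from the last assertion of Lemma \ref{L:collapse} and from Lemma \ref{L:fix} applied to $\E$. Hence the tensors obtained for $|\rho|\to1$ agree. They define the required tensor over $R$, and it is unique.
\end{proof}

\section{Classification over a normal domain}

Let $B$ be a polarized algebroid over a noetherian normal domain $\O$. We extend it to $\O[[\nu]]$, with the constant $\nu$ and the $\nu$-adic norm. The ring $\O[[\nu]]$ is again noetherian and normal. So, by Theorem \ref{T:reg}, a K\"ahler-Poisson tensor $g_\nu$ over it defines a product
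\begin{equation}\label{E:Q}
 Q(g_\nu)=\sum_{r\ge0}\nu^rC_r(g_\nu).
\end{equation}

\begin{theorem}\label{T:alg}
The mapping $Q$ is a bijection from the K\"ahler-Poisson tensors over $\O[[\nu]]$ onto the products over $\O[[\nu]]$. It commutes with injective homomorphisms of such domains $\O$ compatible with the frames.
\end{theorem}
\begin{proof}
Let first $\O=F$ be a field. Let $\K$ be the completion of the field of Puiseux series in $\nu$ over the algebraic closure of $F$. The derivations of $F$ extend uniquely to the algebraic closure and then coefficientwise to $\K$. We regard a product as a product over $R$, with the constant $\zeta$ and $\lambda=\nu$.

The tensor $\pi$ of Theorem \ref{T:disc} is unique. So it is invariant under the substitutions $\zeta\mapsto c\zeta$, $c\in\C^\times$, under the Galois group of $F$, and under the multiplications of the roots of $\nu$ by roots of unity. Hence its entries lie in $F[[\nu]]$. Since $\|\pi\|\le|\nu|$, we have $\pi=\nu g_\nu$. Thus $Q$ is bijective for fields.

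In general, let $F$ be the field of fractions of $\O$. A product over $\O[[\nu]]$ equals $Q(g_\nu)$ for a unique $g_\nu$ over $F[[\nu]]$. Let $\pp$ be a prime of height one. The completion of $\O_\pp$ is isomorphic to $k[[\zeta]]$ for a field $k\supset\C$. Construct $\K$ from $k$ as above. Then $k[[\zeta]][[\nu]]\subset R$ and the frame is integral. Theorem \ref{T:disc} and the same invariance argument give a preimage of our product over $k[[\zeta]][[\nu]]$. By uniqueness over the field $k((\zeta))$, this preimage is $g_\nu$. So the coefficients of $g_\nu$ lie in every $\O_\pp$, and therefore in $\O$.
\end{proof}

\section{Classification on a K\"ahler-Poisson manifold}

In this section $z$ stands for all the $2n$ variables $z^k,\bar z^l$. A \emph{datum} over a ring $A$ is a series $\varphi\in A[[z]]$, which defines the divergence, together with either a K\"ahler-Poisson tensor or a product over $A[[z,\nu]]$. By Lemma \ref{L:prod}(a), the data of each of the two kinds are the $A$-points of an affine scheme. Over a field, Theorem \ref{T:alg} assigns to each datum a \emph{partner} of the other kind. This correspondence commutes with field extensions.

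\begin{lemma}\label{L:val}
Passing to the partner commutes with ultraproducts of fields. If $V$ is a valuation ring, the partner of a datum over $V$ is defined over $V$, and passing to the partner commutes with reduction modulo any prime ideal of $V$.
\end{lemma}
\begin{proof}
{\it Ultraproducts.} Consider tensors over $k_i[[z,\nu]]$, and let $k$ be an ultraproduct of the fields $k_i$. Let $L$ be the ultraproduct of the fields of fractions of $k_i[[z,\nu]]$. The rank of the tensors is the same for almost all $i$, so the operators $C_r$ commute with the passage to $L$.

The elements $(f_i)\in L$ with $\lim\ord f_i>-\infty$ along the ultrafilter form a valuation ring. Here $\ord$ is the order of vanishing at the origin. A partial derivative lowers the order by at most one, so it is logarithmic on this ring. The image of the ultraproduct of the rings $k_i[[z,\nu]]$ in the residue field is $k[[z,\nu]]$. By Proposition \ref{P:spec}, $Q$ commutes with ultraproducts. Hence so does its inverse.

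{\it Rank one, from tensors to products.} Let $V$ have rank one, and let $\K_0$ be the completed algebraic closure of its field of fractions. For $\rho\in\K_0$ with $0<|\rho|<1$, the ring $V[[z,\nu]]$ lies in the Tate algebra over $\K_0$ in the variables $z/\rho$ and $\nu/\rho$. Denote the Gauss norm of that algebra by $|\cdot|_\rho$. Theorem \ref{T:reg} and Proposition \ref{P:spec}, used with the frame $\rho\,\p/\p z$, give $|C_r(g_\nu)|_\rho\le|\rho|^{-2r}$. Letting $|\rho|\to1$, we see that $C_r(g_\nu)$ is defined over $V$.

Choose $|\rho_i|\to1$ and set $v_i(f)=\log|f|_{\rho_i}/\log|\rho_i|$. The fractions of elements of $V[[z,\nu]]$ with $\lim v_i(f)>-\infty$ along a nonprincipal ultrafilter form a valuation ring. The partial derivatives are logarithmic on it. It contains $V[[z,\nu]]$, and such a series lies in its maximal ideal exactly when all its coefficients are nonunits. By Proposition \ref{P:spec}, $Q$ commutes with reduction.

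{\it Rank one, from products to tensors.} Consider a product over $V[[z,\nu]]$. Apply Theorem \ref{T:alg} to the Tate algebra $\O$ over $\K_0$ in the variables $z/\rho$. We find that the partner $g_\nu=\sum\nu^jg_j$ has $g_j\in\O$. Let $\K$ be the completed algebraic closure of the field of fractions of $\O$ for the Gauss norm. Derivations of norm at most one extend to $\K$ with the same bound, because the residue characteristic is zero and all finite extensions are tame.

Set $\nu=\rho^3\zeta$, with $\zeta$ constant, and use the frame $\rho\,\p/\p z$. By Lemma \ref{L:prod}(a) we obtain a product over $R$ with $\|G\|\le|\rho|$. Theorem \ref{T:disc}, with $\lambda=\rho$, gives a tensor $\pi$ with $\|\pi\|\le|\rho|$. The frame is integral on every smaller disc, so $\|\pi\|=\|G\|$ on each of them. Hence $\pi$ vanishes at $\zeta=0$. Then $\sum C_r(\pi)$ also converges $\zeta$-adically, and $\pi=\nu g_\nu$ by Theorem \ref{T:alg} for the field $\K$. This gives $|g_j|_\rho\le|\rho|^{-3j}$. Letting $|\rho|\to1$, we see that $g_\nu$ is defined over $V$. Compatibility with reduction follows from that of $Q$.

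{\it Arbitrary rank.} Let $\mathrm{Spec}\,A$ be the scheme of data of one kind. Let $c$ be one Taylor coefficient of the partner. At a point $\pp$ we have $c=f/f'$ for some $f,f'\in A$ with $f'\notin\pp$. This formula holds, with $f'\neq0$, on a constructible set containing $\pp$. Otherwise an ultraproduct of counterexamples would be a counterexample at $\pp$. The constructible topology is compact, so finitely many such sets cover the scheme. Let $f_1,\ldots,f_j\in V$ be the values on our datum of all the elements of $A$ that occur in these sets and formulas.

For primes $\qq\subset\qq'$ of $V$, consider the statement that the value of $c$ at $\qq$ lies in $(V/\qq)_{\qq'}$ and reduces to the value at $\qq'$. This relation between primes is transitive. It holds if no $f_i$ lies in $\qq'\setminus\qq$, since then the same formula applies at both primes. It holds for adjacent primes by the case of rank one. For each nonzero nonunit $f_i$, the largest prime not containing it and the smallest prime containing it are adjacent. So any two primes are joined by finitely many steps of these two kinds.
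\end{proof}

It follows that if two partners are both defined over a domain $A$, then their images under any homomorphism from $A$ to a domain are partners. Indeed, one applies Lemma \ref{L:val} to a valuation ring dominating the localization of $A$ at the kernel. We can now prove the main result.

\begin{theorem}\label{T:main}
Let $M$ be a complex manifold with a smooth volume form. There is a bijection $Q$ from the formal K\"ahler-Poisson tensors $g_\nu=g_0+\nu g_1+\ldots$ on $M$ onto the star products with separation of variables on $M$. At each point, the Taylor series of $Q(g_\nu)$ is obtained from those of $g_\nu$ and of the volume form by formula (\ref{E:Q}). Moreover:

{\rm(i)} the coefficients of $Q(g_\nu)$ at $\nu$ and $\nu^2$ are $g_0$ and $g_1+C_2(g_0)$;

{\rm(ii)} where $g_0$ is nondegenerate, $Q(g_\nu)$ is the star product with the potential (\ref{E:pot}) for $\pi=g_\nu$ and $\hbar=\nu$.

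In particular, the star products with separation of variables on a K\"ahler-Poisson manifold $(M,g_0)$ are in bijection with the formal K\"ahler-Poisson deformations of $g_0$.
\end{theorem}
\begin{proof}
Consider a smooth formal tensor or a star product with separation of variables on a coordinate chart. At each point $q$ its Taylor series, together with that of the volume form, is a datum $D_q$ over $\C$. Fix one component of the partner of $D_q$ at one power of $\nu$, and write it as
\[
 F_q(z)=\sum_\alpha c_\alpha(q)\,z^\alpha/\alpha! .
\]
We will show that $c_0$ is smooth and that its derivatives are the $c_\alpha$.

Let $q_i\to q$ with $q_i\neq q$, and choose a nonprincipal ultrafilter. The bounded elements of the ultrapower of $\C$ form a valuation ring $V$. Those which are $O(|q_i-q|^j)$ for all $j$ form a prime ideal $\qq$. By Borel's lemma there is a homomorphism $\psi:\C[[u]]\to V/\qq$ which sends the Taylor series at $q$ of a smooth function $f$ to the sequence $f(q_i)$.

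The data $D_{q_i}$ define a datum over $V$. By Lemma \ref{L:val}, its partner is given by the sequences $c_\alpha(q_i)$. Modulo $\qq$, this datum is the image under $\psi$ of the datum $D_q(u+z)$ over $\C[[u]]$. By Theorem \ref{T:alg}, the partner of $D_q(u+z)$ has the component $F_q(u+z)$. Therefore
\[
 (c_\alpha(q_i))\equiv\psi\bigl((\p^\alpha F_q)(u)\bigr)\pmod\qq .
\]
In particular, along the ultrafilter,
\[
 c_\alpha(q_i)=c_\alpha(q)+\sum_jc_{\alpha+1_j}(q)\,(q_i-q)^j+O(|q_i-q|^2),
\]
where $(q_i-q)^j$ is the $j$th of the $2n$ coordinates and $1_j$ is the $j$th unit multi-index. The sequence was arbitrary. So each $c_\alpha$ is differentiable at every point, with the partial derivatives $c_{\alpha+1_j}$. This proves the claim.

We thus obtain smooth objects whose Taylor series at all points are the partners of the given ones. They satisfy the Jacobi identity or the associativity condition, since their Taylor series do. The orders of the bidifferential operators are bounded by Lemma \ref{L:prod}(a). The constructions on different charts agree because $C_r$ does not depend on the frame, and the two mappings are mutually inverse by Theorem \ref{T:alg}.

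Property (ii) is the definition of $C_r$. Property (i) follows from Proposition \ref{P:spec} for the ring of series in $\nu$ over the field of fractions of $\C[[z]]$, which gives $C_2(g_\nu)\equiv C_2(g_0)$ modulo $\nu$.
\end{proof}

The bijection depends on the volume form and commutes with the biholomorphisms preserving it. We end with two consequences. The first solves the extension problem studied in \cite{Ext}.

\begin{corollary}
Let $g_0$ be nondegenerate on a dense open subset $\Omega\subset M$, and let $\ast$ be a star product with separation of variables on $(\Omega,g_0)$. Determine $g_\nu$ on $\Omega$ recursively by the condition that (\ref{E:pot}), with $\pi=g_\nu$ and $\hbar=\nu$, is a potential of the classifying form of $\ast$. Then $\ast$ extends smoothly to $M$ if and only if $g_\nu$ does.
\end{corollary}
\begin{proof}
A smooth extension of either object satisfies its defining identity by continuity. It remains to apply Theorem \ref{T:main} on $M$ and on $\Omega$.
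\end{proof}

According to \cite{Inf}, the deformation groupoid of a pair of star products with separation of variables lies over $g_0+\e h$, where the bracket of $h$ is the antisymmetrized difference of their coefficients at $\nu^2$. So Theorem \ref{T:main}(i) describes all the groupoids that occur.

\begin{corollary}
The deformation groupoid with separation of variables over $(M,g_0+\e h)$ is the deformation groupoid of a pair of star products with separation of variables if and only if $h=g_1-\hat g_1$ for two formal K\"ahler-Poisson tensors $g_0+\nu g_1+\ldots$ and $g_0+\nu\hat g_1+\ldots$.
\end{corollary}

\end{document}
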